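\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,a4}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\sC}{\mathcal C}
\newcommand{\sD}{\mathcal D}
\newcommand{\sE}{\mathcal E}
\newcommand{\sG}{\mathcal G}
\newcommand{\sH}{\mathcal H}
\newcommand{\sL}{\mathcal L}
\newcommand{\sM}{\mathcal M}
\newcommand{\sN}{\mathcal N}
\newcommand{\sO}{\mathcal O}
\newcommand{\sQ}{\mathcal Q}
\newcommand{\sV}{\mathcal V}
\newcommand{\fS}{\mathfrak S}
\newcommand{\fV}{\mathfrak V}
\newcommand{\fY}{\mathfrak Y}
\newcommand{\A}{\mathbb A}
\newcommand{\B}{\mathbb B}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\renewcommand{\P}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
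\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Sym}{Sym}
\newcommand{\Crys}{{\rm Crys}}
\newcommand{\pr}{{\rm pr}}

\title{Lefschetz theorems for crystals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
An isocrystal on the crystalline site of a smooth projective variety of
dimension at least two has the same subobjects as its restriction to any
smooth ample divisor. This confirms an expectation of Esnault and Shiho in
its strongest form. Moreover, an isocrystal is convergent as soon as it is
convergent on one curve with ample normal bundle. We also show that the
Chern classes of its lattices are torsion modulo algebraic equivalence.
\end{abstract}
\maketitle

\section{Introduction}\label{intro}

If $Y$ is a smooth ample divisor on a smooth complex projective variety $X$
of dimension at least two, the fundamental group of $Y$ surjects onto that
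of $X$. So an irreducible integrable connection on $X$ remains irreducible
on $Y$.

\medskip

Algebraically this is seen in two steps. The connection propagates a
horizontal subbundle from $Y$ to the formal completion of $X$ along $Y$, and
ampleness makes the formal subbundle algebraic. For crystals in
characteristic $p>0$ the first step fails, as a crystal propagates its
subobjects only to divided power thickenings. For the second step one would
like to have a projective lift of $X$, which need not exist.

\medskip

Our first goal is to show that the conclusion nevertheless holds. Let $k$ be
a perfect field of characteristic $p>0$, put $W=W(k)$ and $K=W[1/p]$, and
write $F$ for the absolute Frobenius. Varieties are connected. We denote by
$\Crys(X/W)$ the category of crystals of finite presentation on $X/W$. By an
{\it isocrystal} we mean any object of $\Crys(X/W)_\Q$. A {\it lattice} of
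an isocrystal is a $p$-torsion free crystal representing it.

\begin{thm}\label{thm:lef}
Let $X$ be a smooth projective variety over $k$ of dimension at least two,
and let $Y\subset X$ be a smooth ample divisor. For every isocrystal $\sE$
on $X$, restriction is a bijection from the subobjects of $\sE$ to the
subobjects of $\sE|_Y$. In particular, the functor
\[
 \Crys(X/W)_\Q\longrightarrow \Crys(Y/W)_\Q
\]
is fully faithful and preserves irreducibility.
\end{thm}

In Tannakian terms, the crystalline fundamental group of $Y$ surjects onto
that of $X$. Esnault and Shiho \cite[Section~6]{ES19} expected that every
irreducible isocrystal remains irreducible on some ample divisor, and
suggested that one divisor might serve for all isocrystals. By
Theorem~\ref{thm:lef}, every smooth ample divisor does. They proved a result
in this direction for divisors of large degree, assuming lifts to $W_2(k)$,
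rank at most $p$, and a lattice with stable reduction. Lefschetz theorems
for overconvergent isocrystals are due to Abe--Esnault \cite{AE19} and
D'Addezio \cite{DAd23}, who find a suitable curve for a given object, and in
a weak form to Lazda--P\'al \cite[Thm.~7.7]{LP17}. On a projective variety
these three results concern convergent isocrystals only.

\medskip

Convergence is a strong restriction, as non-convergent isocrystals exist on
every projective curve of positive genus. It is a condition on the Taylor
series of the connection in all directions. Our second theorem says that the
direction tangent to one positively embedded curve controls all the others.

\begin{thm}\label{thm:conv}
Let $X$ be a smooth projective variety over $k$, and let $C\subset X$ be a
smooth projective curve with ample normal bundle. An isocrystal $\sE$ on $X$
is convergent if and only if $\sE|_C$ is convergent.
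\end{thm}

The curve is not required to be a complete intersection, nor to move in $X$.
Since curves lift to $W$, the two theorems describe isocrystals on an
arbitrary $X$ by ordinary differential equations in characteristic zero.

\begin{cor}\label{cor:curve}
Let $C$ be a curve obtained from a smooth projective variety $X$ by taking
smooth ample divisors successively. Let $\sC$ be a smooth projective lift of
$C$ over $W$.
\begin{enumerate}
\item $\Crys(X/W)_\Q$ is equivalent to a full tensor subcategory, closed
under subquotients, of the category of connections on $\sC_K$.
\item If $C(k)\ne\emptyset$, the monodromy group of an isocrystal on $X$ is
the differential Galois group of the associated connection on $\sC_K$.
\item An isocrystal on $X$ is irreducible, semisimple, constant or
convergent if and only if its restriction to $C$ is so. Every Frobenius
structure on the restriction extends uniquely to $X$.
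\end{enumerate}
\end{cor}

We end with a complement to the main theorem of \cite{ES19}. The crystalline
Chern classes of the value $E_X$ of a lattice $E$ vanish, by \cite{ES19} if
$E$ is locally free and by Bhatt \cite{Bha23} in general. Up to torsion, this
vanishing takes place already among cycles.

\begin{thm}\label{thm:chern}
Let $X$ be a smooth projective variety over an algebraically closed field
$k$ of characteristic $p>0$, and let $E\in\Crys(X/W)$ be $p$-torsion free.
For $i\ge1$, the class $c_i(E_X)\in CH^i(X)$ is torsion modulo algebraic
equivalence. If $k=\overline\F_p$, it is torsion.
\end{thm}

The short proof adapts a boundedness argument of Langer \cite{Lan21}, who
used the Higgs--de Rham flow on varieties lifting to $W_2(k)$.

\begin{remark}
The problem behind \cite{ES19} is de Jong's conjecture that isocrystals on a
simply connected smooth projective variety are constant. We do not prove it
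here. Nor do we prove a finite index version of Theorem~\ref{thm:lef} for
the curves of Theorem~\ref{thm:conv}.
\end{remark}

Let us describe the proof of Theorem~\ref{thm:lef}.

\medskip

Although $X$ need not lift, the affine variety $X\setminus Y$ does. In the
generic fibre of a lift we take a ball $B$ of radius slightly larger than
$1$. Its boundary sphere lies in the tube of $Y$, and its points satisfy the
equations of $X$ up to a small error. A power of Frobenius removes this
error and pushes the sphere so close to $Y$ that crystals on $Y$ can be
evaluated on it. Thus $\sE$ gives a vector bundle on $B$, and a subobject of
$\sE|_Y$ gives a subbundle on the sphere. The subbundle extends to $B$ by a
non-archimedean Hartogs theorem, and we then descend along Frobenius. See
Sections~\ref{s:values} and~\ref{s:lef}.

\medskip

The proof of Theorem~\ref{thm:conv} goes as follows.

\medskip

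On a tube of radius $r$ around $C$, with $r$ small, $\sE$ is isomorphic to
the canonical extension of $\sE|_C$. Outside finitely many discs of $C$ we
model this tube on the normal bundle. The Taylor coefficients of the
isomorphism then become sections of increasingly negative bundles. A Schwarz
lemma improves the radius of convergence from $r$ to $r^{1-\delta}$, with
$\delta>0$ independent of $r$. So the isomorphism exists on the whole open
tube, and the estimates of Dwork and Robba give convergence on $X$. The
argument is in the spirit of the formal principle for positive embeddings of
complex manifolds \cite{Hir81}. See Section~\ref{s:conv}.

\medskip

Theorem~\ref{thm:chern} is proved in Section~\ref{s:chern}.

\section{Values of isocrystals on rigid spaces}\label{s:values}

In this section we fix the formalism and show that Frobenius creates no new
subobjects. The letter $L$ denotes a finite extension of $K$, and $\B^d$ the
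closed unit polydisc. Rigid spaces are reduced and separated. For an
affinoid $Z$, we write $\sO^+(Z)$ for the ring of functions bounded by $1$.

\subsection{Subobjects}\label{ss:sub}
Let $\sE$ be an isocrystal on a smooth variety $X$. Let $V\subset X$ be an
affine open, with a smooth formal lift $\fV$ over $W$. Crystals on $V$ are
coherent $\sO_\fV$-modules with a quasi-nilpotent integrable connection
\cite[Thm.~6.6]{BO78}. So $\sE$ gives a vector bundle with connection
$\sE_\fV$ on the generic fibre $\fV_K$. The intersection of a horizontal
subbundle with a lattice is a saturated subcrystal. Hence the subobjects of
$\sE|_V$ are the horizontal subbundles of $\sE_\fV$, and subobjects glue in
the Zariski topology.

We use two standard facts on a connected smooth rigid space.
\begin{enumerate}
\item[(a)] Horizontal maps have constant rank. So two horizontal maps, or
two horizontal subbundles, which agree at one point are equal.
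\item[(b)] A saturated coherent subsheaf of a bundle with connection which is
horizontal on a non-empty admissible open is a horizontal subbundle. Indeed
its second fundamental form takes values in a torsion free sheaf.
\end{enumerate}
By (a), two subobjects of $\sE$ which agree on a non-empty smooth subvariety
are equal.

\begin{remark}\label{rem:graph}
A pull-back functor between categories of isocrystals is exact and preserves
ranks, so it is faithful. If it is bijective on the subobjects of every
object, it is also full, as one sees by considering graphs of morphisms.
\end{remark}

\subsection{Maps modulo $\varpi$}\label{ss:maps}
Let $Z$ be a rigid space over $L$, and let $\varpi\in L$ satisfy
$|p|\le|\varpi|<1$. A {\it map modulo $\varpi$} from $Z$ to $X$ is a family
of morphisms of schemes
\[
 \Spec(\sO^+(Z_i)/\varpi)\longrightarrow X,
\]
given on an admissible affinoid covering $(Z_i)$ of $Z$ and compatible on
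the intersections. For example, $\fV_L$ has a tautological map to $X$. For
another example, let $X\subset\P^M_k$ be defined by forms $g_\nu$, with
lifts $\tilde g_\nu$ over $W$. A morphism $Z\to\P^{M,{\rm an}}_L$ gives a
map modulo $\varpi$ to $X$ if its homogeneous coordinates $T_i$, normalized
by $\max|T_i|=1$, satisfy $|\tilde g_\nu(T)|\le|\varpi|$.

Let $g$ be a map modulo $p$. As $k$ is perfect, crystals over $W$ are the
same as crystals over $\Z_p$. So we may pull back a lattice of $\sE$ by $g$
and evaluate it on the divided power thickenings $\sO^+(Z_i)/p^j$. Passing
to the limit, inverting $p$ and gluing, we get a coherent sheaf
\[
 \sE(Z,g)
\]
on $Z$, functorial in $(Z,g)$ and in $(X,\sE)$. Locally $g$ lifts to a
morphism $\tilde g$ to some $\fV$, and then $\sE(Z,g)=\tilde g^*\sE_\fV$.
Thus $\sE(Z,g)$ is a vector bundle, and it is exact in $\sE$. Two lifts of
$g$ give the Taylor isomorphism
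\begin{equation}\label{taylor}
 \tilde g_2^*\sE_\fV\cong\tilde g_1^*\sE_\fV ,
\end{equation}
which is horizontal if $Z$ is smooth.

Let $a$ be a map modulo $\varpi$, and let $q=p^n$ satisfy
$|\varpi|^q\le|p|$. The $q$-th power is a ring homomorphism
$\sO^+/\varpi\to\sO^+/p$. It turns $a$ into a map modulo $p$, which we denote
by $a^{[q]}$. If $a$ is the tautological map of $\fV_L$, then
\begin{equation}\label{frobvalue}
 \sE(\fV_L,a^{[q]})=(F^{n*}\sE)_\fV\otimes_KL .
\end{equation}

\subsection{Descent along Frobenius}
The following is a variant of Dwork's Frobenius descent. For full
faithfulness on locally free crystals, see \cite[Ex.~7.3.4]{Ogu94}.

\begin{prop}\label{prop:frob}
Let $\sE$ be an isocrystal on a smooth variety $X$. Then $F^*$ is a bijection
from the subobjects of $\sE$ to those of $F^*\sE$. In particular, $F^*$ is
fully faithful.
\end{prop}

\begin{proof}
The map is injective because $F^*$ is exact and preserves ranks. So the
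question is local. Let $\fV$ have \'etale coordinates $t_1,\dots,t_d$, and
let $\phi$ be the Frobenius lift with $\phi^*t_i=t_i^p$. It is finite and
faithfully flat. Let $\sL$ be a horizontal subbundle of $\sH=\phi^*\sE_\fV$.

Put $L=K(\pi)$ with $\pi^p=p$, and $Z=\fV_L\times\B^d$ with coordinates
$u_i$ on $\B^d$. Let $p_1:Z\to\fV_L$ be the projection. Let $p_2$ be the
morphism congruent to $p_1$ modulo $\pi$ with $p_2^*t_i=t_i+\pi u_i$. Then
$\phi p_1\equiv\phi p_2$ modulo $p$. So \eqref{taylor} gives a horizontal
isomorphism $\epsilon:p_2^*\sH\to p_1^*\sH$, which is the identity for
$u=0$. By (a), it carries $p_2^*\sL$ to $p_1^*\sL$.

Let $R$ be the generic fibre over $L$ of $\fV\times_{\phi,\fV,\phi}\fV$. For
$f\in\sO(\fV)$, the element $(1\otimes f-f\otimes1)^p$ is divisible by $p$.
So the two projections of $R$ are congruent modulo $\pi\sO^+(R)$. They are
therefore the composites of $p_1$ and $p_2$ with a morphism $R\to Z$. The
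pull-back of $\epsilon$ to $R$ is the descent datum of $\sH=\phi^*\sE_\fV$,
and we have seen that it respects $\sL$. By flat descent, $\sL=\phi^*\sL_0$
for a subbundle $\sL_0\subset\sE_\fV$. Finally $\sL_0$ is horizontal, since
$\phi^*\Omega^1\to\Omega^1$ is injective on $\fV_K$.
\end{proof}

\section{Extension of subobjects from an ample divisor}\label{s:lef}

In this section we prove Theorem~\ref{thm:lef}. Put $d=\dim X\ge2$.

\subsection{The ball theorem}
Extension theorems of the following kind are classical in rigid geometry
\cite{Lut76}; compare also \cite{Fal80}. We include a proof. Let $\pi$ be a
uniformizer of $L$ and $\kappa$ the residue field.

\begin{lem}\label{lem:ball}
Let $B$ be a smooth affinoid of pure dimension $d$ over $L$, with a finite
morphism $\varrho:B\to\B^d$. Let $\Sigma\subset\A^d_\kappa$ be closed of
codimension at least two. Let $S\subset B$ be the set of points whose image
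does not specialize into $\Sigma$. If $\sV$ is a vector bundle on $B$, every
subbundle $\sL$ of $\sV|_S$ is the restriction of a coherent subsheaf of
$\sV$.
\end{lem}

\begin{proof}
Put $P=\sO_L\langle z_1,\dots,z_d\rangle$ and
$\fS=\Spf P\setminus\Sigma$. The morphism $\varrho$ is flat, so
$Q=\varrho_*(\sV|_S/\sL)$ is a vector bundle on $\fS_L$, say of rank $s$. Let
$\sQ$ be the double dual of a coherent model of $Q$ on $\fS$. It is again a
model of $Q$, and it has no $\pi$-torsion. As $\sQ$ is a dual, $\sQ/\pi$
embeds into a dual on $\A^d_\kappa\setminus\Sigma$. So $\sQ/\pi$ is torsion
free of rank $s$. It therefore embeds into the restriction of a reflexive
sheaf of rank $s$ on $\A^d_\kappa$. Since $\Sigma$ has codimension at least
two, $H^0(\sQ/\pi)$ is a finite $\kappa[z]$-module of rank at most $s$.

The $P$-module $\Gamma=H^0(\fS,\sQ)$ is $\pi$-adically separated, and
$\Gamma/\pi\Gamma\subset H^0(\sQ/\pi)$. As $P$ is complete, $\Gamma$ is
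finite over $P$, of rank at most $s$. It is also torsion free.

Let $\widetilde\sL\subset\sV$ be given by the kernel of the $\sO(B)$-linear
map
\[
 \sV(B)\longrightarrow Q(\fS_L)=\Gamma[1/p].
\]
Then $\varrho_*(\sV/\widetilde\sL)$ embeds into a free sheaf and has rank at
most $s$. On $\fS_L$ it surjects onto $Q$, so it equals $Q$ there.
\end{proof}

\subsection{A ball in the complement of $Y$}\label{ss:ball}
The variety $X\setminus Y$ is smooth and affine. By \cite[Thm.~6]{Elk73} it
is the special fibre of a smooth $W$-scheme $\Spec A$ of pure relative
dimension $d$. We put $x_0=1$, and choose an integer $m$ and generators
$x_1,\dots,x_M$ of $A$ such that
\begin{itemize}
\item $mY$ is very ample, and the reductions $\bar x_0,\dots,\bar x_M$ lie in
and span $H^0(X,\sO(mY))$;
\item the sections $\bar x_0,\dots,\bar x_d$ have no common zero on $X$.
\end{itemize}
For $m$ large and divisible, any finite set of generators can be enlarged to
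such a set.

Thus $X\subset\P^M_k$, and $T_0=0$ cuts out $mY$. Let $g_\nu$ be finitely
many forms generating the ideal of $X$. The homogeneous coordinate ring is
finite over $k[T_0,\dots,T_d]$. So we may include among the $g_\nu$, for each
$j>d$, a monic polynomial in $T_j$ over $k[T_0,\dots,T_d]$. Lift the $g_\nu$
to forms $\tilde g_\nu$ of the same shape. In $A$ one has
\begin{equation}\label{error}
 \tilde g_\nu(x_0,\dots,x_M)=p\,h_\nu(x_1,\dots,x_M)
\end{equation}
for polynomials $h_\nu$ over $W$.

Let $e$ be an integer larger than the degrees of the $h_\nu$. One more lower
bound on $e$ is imposed in Subsection~\ref{ss:charts}. Choose a finite Galois
extension $L/K$ with an element $\varpi$ such that $\varpi^e=p$, and choose
$q=p^n\ge me$. Put $z_j=\varpi x_j$ and
\[
 B=\{|z_j|\le1\text{ for all }j\}\subset(\Spec A_L)^{\rm an}.
\]
This is a smooth affinoid of pure dimension $d$. The right hand side of
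\eqref{error} lies in $\varpi\sO_L[z_1,\dots,z_M]\subset A_L$. So the monic
equations show that the ring $\sO_L[z_1,\dots,z_M]$ is, modulo $\varpi$,
finite over $\sO_L[z_1,\dots,z_d]$. Completing, we see that
\[
 \varrho=(z_1,\dots,z_d):B\longrightarrow\B^d
\]
is finite.

By \eqref{error} again, $(x_0:\dots:x_M)$ defines a map $a$ modulo $\varpi$
from $B$ to $X$. We put
\[
 \sV=\sE(B,a^{[q]}),\qquad
 S=\{\max_{1\le i\le d}|z_i|=1\}\subset B .
\]
Where $|z_i|=1$, one has $x_0/x_i=\varpi/z_i$. So $a|_S$ factors through
$mY$. Since $q\ge me$, the map $a^{[q]}|_S$ factors through $Y$.

Now let $\sL$ be a subobject of $\sE|_Y$. Then $\sL(S,a^{[q]})$ is a
subbundle of $\sV|_S$. By Lemma~\ref{lem:ball} with $\Sigma=\{0\}$, there is
a coherent subsheaf
\begin{equation}\label{extended}
 \widetilde\sL\subset\sV\quad\text{with}\quad
 \widetilde\sL|_S=\sL(S,a^{[q]}).
\end{equation}

\subsection{Comparison with local lifts}\label{ss:charts}
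Cover $Y$ by finitely many affine opens $V\subset X$, each meeting $Y$, with
the following properties. There is a smooth lift $\Spec A_V$ of $V$ with
\'etale coordinates $t=t_1,t_2,\dots,t_d$, where $t$ lifts an equation of
$Y\cap V$. For some $i$ with $1\le i\le d$, the section $\bar x_i$ has no
zero on $V$. Let $\fV$ be the formal completion of $\Spec A_V$, and put
$\fY=\{t=0\}\subset\fV$.

Choose $\xi_j\in A_V$ lifting $t^m\bar x_j$, with $\xi_0=t^m$. Then $\xi_i$
is a unit on $\fV$. As $A$ is smooth, the map $A\to\sO(V\setminus Y)$ lifts
to a homomorphism $\psi^*$ from $A$ to the weak completion $A_V[1/t]^\dagger$
\cite[Thm.~2.4.4]{vdP86}. By the definition of weak completion, there is an
integer $c$ such that
\begin{equation}\label{psi}
 \psi^*x_j=\frac{\xi_j}{t^m}+\sum_{l\ge1}b_{jl}\Bigl(\frac p{t^c}\Bigr)^l,
 \qquad b_{jl}\in A_V .
\end{equation}
None of these data depends on $e$. Consider the Laurent covering of $\fV_L$
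by
\[
 V^{\rm in}=\{|t^m|\le|\varpi|\},\qquad V^{\rm out}=\{|t^m|\ge|\varpi|\}.
\]
We take $e$ so large that, for each $V$, the homomorphism $\psi^*$ takes
values in $\sO(V^{\rm out})$ and the sums in \eqref{psi} are bounded there by
$|\varpi|$. Then \eqref{psi} shows the following.
\begin{enumerate}
\item[(i)] One has $|\psi^*z_j|\le1$. So we get a morphism
$\psi:V^{\rm out}\to B$.
\item[(ii)] One has $|\psi^*x_i|=|t|^{-m}$. So $\psi$ maps
$V^{\rm in}\cap V^{\rm out}$ to $S$.
\item[(iii)] One has $\psi^*(x_j/x_i)\equiv\xi_j/\xi_i$ modulo $\varpi$. So
$a\circ\psi$ is the tautological map modulo $\varpi$, which we denote by
$\tau$.
\end{enumerate}

Put $\sH=(F^{n*}\sE)_\fV\otimes_KL$. By \eqref{frobvalue} and (iii),
\begin{equation}\label{outer}
 \sH|_{V^{\rm out}}=\psi^*\sV .
\end{equation}
On $V^{\rm in}$ the map $\tau^{[q]}$ factors through $Y$. So we have a
subbundle
\[
 \sL^{\rm in}=\sL(V^{\rm in},\tau^{[q]})\subset\sH|_{V^{\rm in}} .
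\]
It is horizontal. Indeed, let $\iota:V^{\rm in}\to\fV_L$ be the inclusion.
Let $\pr:V^{\rm in}\to\fY_L$ be the retraction given by the coordinates, and
$\phi$ the Frobenius lift with $\phi^*t_j=t_j^p$. Both $\phi^n\iota$ and
$\phi^n\pr$ lift $\tau^{[q]}$, and the horizontal isomorphism \eqref{taylor}
identifies $\sL^{\rm in}$ with $\pr^*\phi^{n*}\sL_\fY$. This also shows that
$\sL^{\rm in}$ restricts to $(F^{n*}\sL)_\fY\otimes_KL$ on $\fY_L$.

\subsection{Proof of Theorem~\ref{thm:lef}}
By Subsection~\ref{ss:sub} and Remark~\ref{rem:graph}, we only have to show
that $\sL$ extends to a subobject of $\sE$.

By \eqref{outer}, the image of $\psi^*\widetilde\sL$ is a coherent subsheaf
of $\sH|_{V^{\rm out}}$. By \eqref{extended}, (ii) and (iii), it agrees with
$\sL^{\rm in}$ on $V^{\rm in}\cap V^{\rm out}$. Glue the two, and let
$\sM\subset\sH$ be the saturation of the result. Every connected component of
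$\fV_L$ meets $\fY_L$. So $\sM$ is a horizontal subbundle by (b). By (a) it
is determined by its restriction to $\fY_L$, hence stable under
${\rm Gal}(L/K)$. Thus it comes from a subobject of $F^{n*}\sE|_V$ whose
restriction to $Y\cap V$ is $F^{n*}\sL$.

As $d\ge2$, the divisor $Y$ is connected, hence irreducible. So the
intersection of any two of the $V$ meets $Y$, and our subobjects agree on it.
They glue to a subobject of $F^{n*}\sE$ on an open neighbourhood $X^\circ$ of
$Y$.

The complement $X\setminus X^\circ$ is projective and affine, hence finite.
Let $V'$ be an affine neighbourhood of one of its points. A Noether
normalization $V'\to\A^d_k$ lifts to a finite morphism $\fV'_K\to\B^d$. We
apply Lemma~\ref{lem:ball}, taking for $\Sigma$ the image of
$V'\setminus X^\circ$, and saturate the resulting subsheaf. By (b) it defines
a subobject on $V'$, and by (a) this subobject agrees with ours on
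$V'\cap X^\circ$.

We now have a subobject of $F^{n*}\sE$ on $X$ which extends $F^{n*}\sL$. By
Proposition~\ref{prop:frob} on $X$, it equals $F^{n*}\sE'$ for some
$\sE'\subset\sE$. By the same proposition on $Y$, we have $\sE'|_Y=\sL$.
\qed

\section{Convergence along a curve with ample normal bundle}\label{s:conv}

In this section we prove Theorem~\ref{thm:conv} and
Corollary~\ref{cor:curve}. All radii lie in $p^\Q$, and $L$ is enlarged so
that they are absolute values of elements of $L$.

\subsection{Convergent isocrystals}
We use the following facts from \cite[Section~2, Cor.~4.10]{Ogu84} and
\cite[Sections~2.2, 2.4]{Ber96}. An isocrystal $\sE$ is convergent if and
only if, on local lifts with \'etale coordinates,
\begin{equation}\label{convdef}
 \|\nabla^\alpha v/\alpha!\|\,\eta^{|\alpha|}\longrightarrow0
 \quad\text{as }|\alpha|\to\infty
\end{equation}
for all sections $v$ of $\sE_\fV$ and all $\eta<1$. For a convergent
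isocrystal, the functor $\sE(Z,g)$ extends to maps $g$ defined only on the
reduced schemes $\Spec(\sO^+(Z_i)/p)_{\rm red}$, again with horizontal Taylor
isomorphisms. In particular, $\sE_\fV$ is trivial on each residue polydisc.
Pull-backs preserve convergence, and $F^*$ is an autoequivalence of the
category of convergent isocrystals.

Condition \eqref{convdef} is insensitive to extension of $k$. So in proving
Theorem~\ref{thm:conv} we assume that $k$ is algebraically closed. The next
lemma is a form of Dwork's transfer principle.

\begin{lem}\label{lem:transfer}
If $\sE_\fV$ has a basis of horizontal sections on the residue polydisc of
one closed point, then $\sE$ is convergent.
\end{lem}

\begin{proof}
We use the theorem of Dwork and Robba (\cite{DR80},
\cite[Ch.~IV, \S3]{DGS94}). Let $U$ be an invertible matrix of size $b$ whose
entries are quotients of analytic functions on the open unit disc over a
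complete extension of $\Q_p$. Write its derivatives as $U^{(s)}=G_sU$. Then
\begin{equation}\label{DR}
 |G_s/s!|\le s^{b-1}\max_{i<b}|G_i|\qquad(s\ge1),
\end{equation}
where $|\ |$ is the upper limit of the Gauss norms as the radius tends to
$1$.

Choose \'etale coordinates $t_1,\dots,t_d$ on $\fV$ centred at the point, and
a basis of $\sE_\fV$ over the fraction field of $\sO(\fV)$. Apply \eqref{DR}
to a solution matrix and to the variable $t_j$, over the field of rational
functions in the other variables completed for the Gauss norm of radius
$\rho<1$. Since $\sO(V)$ injects into $k[[t_1,\dots,t_d]]$, the resulting norm
of an element of $\sO(\fV)$ tends to its supremum norm as $\rho\to1$. So
\eqref{DR} holds for the supremum norm, which is multiplicative. By the
Leibniz rule, $\nabla_j^s/s!$ has operator norm $O(s^{b-1})$ over the
fraction field. The induced norm on the projective module $\sE_\fV$ is
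equivalent to its Banach norm. Hence \eqref{convdef} holds on $V$.

For any other affine open $V'$, repeat the argument at a closed point of
$V\cap V'$.
\end{proof}

\subsection{The comparison map}\label{ss:theta}
From now on $\sG=\sE|_C$ is convergent, and we may assume $d=\dim X\ge2$. A
{\it chart} is an affine open $V$ meeting $C$, with a lift $\fV$ and \'etale
coordinates $(z,t)=(z,t_2,\dots,t_d)$ such that $t=0$ is a lift of $C\cap V$.
The tube $\{|t|<1\}$ is the product of $\{t=0\}$ and an open polydisc. The
value of $\sG$ on it is $\pr^*(\sE_\fV|_{t=0})$, where $\pr$ is the
projection to $\{t=0\}$. On $\{|t|\le|p|\}$, \eqref{taylor} gives a
horizontal isomorphism
\[
 \theta:\sE_\fV\longrightarrow\pr^*(\sE_\fV|_{t=0}).
\]
For $|p|\le r<1$, we say that {\it $\theta$ has radius $r$} if it extends to
$\{|t|\le r\}$. The extension is then a horizontal isomorphism.

This condition does not depend on the chart. Indeed, on the affinoid
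$\{|t|\le r\}$ the bundle of homomorphisms between the two sides is a direct
summand of a free bundle. So the condition is a growth condition on the
supremum norms of the coefficients of finitely many power series in $t$.
These norms do not change when $V$ shrinks. On a common affine open the lifts
of two charts are isomorphic, compatibly with the tubes of radius
$r\ge|p|$ and with $\theta$.

Let $g$ be a $k$-linear map modulo $p$ from $Z$ to $X$. We say that $g$ is
{\it within distance $r$ of $C$} if it factors through $C$ modulo an element
of absolute value $r$. Then $\sE(Z,g)$ and $\sG(Z,g)$ are both defined.

\begin{lem}\label{lem:theta}
Assume that $\theta$ has radius $r$. For $g$ within distance $r$ of $C$,
there is a map $\theta_g:\sE(Z,g)\to\sG(Z,g)$, functorial in $(Z,g)$, which
equals $\theta$ on the tubes $\{|t|\le r\}$ of the charts.
\end{lem}

\begin{proof}
Locally $g$ lifts to a morphism to such a tube $T$, and we pull back
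$\theta$. We must check that this does not depend on the lift. Any pair of
lifts factors through the pair $p_1,p_2:T\times\B^d\to T$, where $p_1$ is the
projection and $p_2$ translates the coordinates by $pu$, for $u\in\B^d$. The
two maps $p_1^*\theta$ and $p_2^*\theta$, compared through the Taylor
isomorphisms of $\sE$ and $\sG$, are horizontal and agree for $u=0$. So they
agree by (a).
\end{proof}

\subsection{Modelling the tube on the normal bundle}\label{ss:model}
Let $N$ be the normal bundle of $C$. Embed $X$ in $\P^M_k$ so that
$H^1(C,\sO(1))=0$. Fix a chart $V\subset\{T_0\ne0\}$, and let $D$ be the
reduced divisor $C\setminus V$ on $C$. It is non-empty. The coordinates
identify the completion of $V$ along $C\setminus D$ with the completion of
$N|_{C\setminus D}$ along the zero section. Using $T_0$, we identify $\sO(1)$
on this completion with the pull-back of $\sO_C(1)$. The coordinates of
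$\P^M_k$ then have expansions
\begin{equation}\label{expansion}
 T_i=\sum_{j\ge0}T_{ij},\qquad
 T_{ij}\in H^0\bigl(C,\sO(1)\otimes\Sym^jN^\vee\otimes\sO(cjD)\bigr),
\end{equation}
with $T_{i0}=T_i|_C$, for some integer $c\ge1$. The linear bound on the poles
is Eisenstein's theorem on algebraic power series: $T_i/T_0$ is separably
algebraic over $k(z,t)$, and at a point of $D$ with uniformizer $h$ one
applies Hensel's lemma after substituting $h^ct$ for $t$. We take $c$ so large
that $N^\vee(cD)$ is globally generated and has no $H^1$. Then the bundles in
\eqref{expansion} are quotients of sums of copies of $\sO(1)$, so they have
no $H^1$ either.

Lift $C$ to a smooth projective curve $\sC$ over $W$, and $D$ to a union of
sections $\sD$. Lift $\sO_C(1)$ and $N$ to bundles $\sO(1)$ and $\sN$ on
$\sC$. Lift each $T_{ij}$ to a section $\tilde T_{ij}$ with poles bounded by
$cj\sD$. Norms of sections, and the norm $\|u\|$ of a point $u$ of the total
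space $\sN_L^{\rm an}$, are taken with respect to these models.

For $y\in D$ let $h_y$ be a local equation of $\sD$. For $\lambda\le1$, let
$\sC_\lambda$ be the affinoid obtained from $\sC_L^{\rm an}$ by removing from
the residue disc of each $y\in D$ the disc $|h_y|<\lambda$. We regard sections
of $\Sym^j\sN^\vee$ as functions on $\sN$, homogeneous of degree $j$. If
$\sigma$ is a section of
$\sO(b)\otimes\Sym^j\sN^\vee\otimes\sO(cj\sD)$ on $\sC$, then
\begin{equation}\label{bound}
 \|\sigma(u)\|\le(\lambda^{-c}\|u\|)^j\quad\text{over }\sC_\lambda .
\end{equation}

Now fix $r$ with $|p|\le r<1$, and define $\lambda$ by $\lambda^c=r^{1/3}$.
Choose global sections $s_\mu$ generating $\sN^\vee(c\sD)$. Inside
$\sN_L^{\rm an}|_{\sC_\lambda}$ consider
\[
 Z=\{\|u\|\le r\},\qquad Z'=\{|s_\mu(u)|\le r^{2/3}\text{ for all }\mu\}.
\]
The space $Z'$ is closed in the product of $\sC_\lambda$ and a polydisc, so it
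is affinoid. Over $\sC_\lambda$ one has
$\|u\|\le\max_\mu|s_\mu(u)|\le\lambda^{-c}\|u\|$. Hence
\begin{equation}\label{incl}
 Z\subset Z'\subset\{\|u\|\le r^{2/3}\},
\end{equation}
and the second inclusion is an equality over $\sC_1$.

\begin{lem}\label{lem:model}
The series $\tilde T_i=\sum_j\tilde T_{ij}$ converge on $Z'$ and define a map
$g$ modulo $p$ from $Z'$ to $X$. It is within distance $r^{2/3}$ of $C$, and
$g|_Z$ is within distance $r$ of $C$.
\end{lem}

\begin{proof}
On $Z'$ one has $\lambda^{-c}\|u\|\le r^{1/3}<1$. So the series converge by
\eqref{bound}, and $\max_i\|\tilde T_i\|=\max_i\|\tilde T_{i0}\|=1$.

Let $\tilde f$ be a form of degree $b$ over $W$, with reduction $f$. The
component of degree $j$ of $\tilde f(\tilde T)$ is a section as in
\eqref{bound}. If $f$ vanishes on $X$, every component is divisible by $p$,
so $\|\tilde f(\tilde T)\|\le|p|$. This gives the map $g$.

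Suppose that $f$ vanishes on $C$. Then the component of degree $0$ is
divisible by $p$. The component of degree $1$ reduces to the class of $f$ in
$\sO(b)\otimes N^\vee$, which has no poles. So locally on $\sC$ it is the sum
of a regular section and $p$ times a section with poles bounded by $c\sD$.
Therefore
\[
 \|\tilde f(\tilde T)\|\le\max\bigl(|p|,\ \|u\|,\ (\lambda^{-c}\|u\|)^2\bigr).
\]
This is at most $r^{2/3}$ on $Z'$, and at most $r$ on $Z$.
\end{proof}

\subsection{The Schwarz lemma}
An ample bundle on a curve in characteristic $p$ is $p$-ample
\cite[Prop.~7.3]{Har66}. So there is $s$ such that $(F^{s*}N)(-D)$ is
globally generated. Put $\varepsilon=p^{-s}$.

\begin{lem}\label{lem:schwarz}
Every section $f$ of $\Sym^j\sN^\vee$ on $\sC_\lambda$ satisfies
\[
 \|f\|_{\sC_1}\le\lambda^{\varepsilon j}\,\|f\|_{\sC_\lambda}.
\]
\end{lem}

\begin{proof}
The bundle $F^{s*}N^\vee$ is a subbundle of a sum of copies of $\sO(-D)$. So
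$F^{s*}\bigl((\Sym^jN^\vee)(nD)\bigr)$ embeds into a sum of copies of
$\sO((p^sn-j)D)$. Thus a non-zero section of $\Sym^jN^\vee$ on $C\setminus D$
has a pole of order $n\ge\varepsilon j$ at some $y\in D$.

We may assume $\|f\|_{\sC_1}=1$, and we apply this to the reduction $\bar f$.
In a basis of $\Sym^j\sN^\vee$ near $y$, the Laurent expansion of $f$ on
$\lambda\le|h_y|<1$ has integral coefficients, and it reduces to the
expansion of $\bar f$ at $y$. So the coefficient of $h_y^{-n}$ has norm $1$.
Hence $f$ has norm at least $\lambda^{-n}$ on the circle $|h_y|=\lambda$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:conv}}
Only the ``if'' part needs proof. Put $\delta=\varepsilon/(4c)$, which does
not depend on $r$. We claim that if $\theta$ has radius $r$, then it has
radius $r^{1-\delta}$.

By Lemma~\ref{lem:model}, the bundle
${\mathcal H}om(\sE(Z',g),\sG(Z',g))$ is defined. As $Z'$ is affinoid, it is
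a direct summand of a free bundle. By Lemma~\ref{lem:theta}, it has the
section $\theta_g$ on $Z$. Let $f\in\sO(Z)$ be a coordinate of $\theta_g$,
and let $f=\sum_jf_j$ be its expansion into homogeneous components. Cauchy's
inequality gives $\|f_j\|_{\sC_\lambda}\le\|f\|_Z\,r^{-j}$. By
Lemma~\ref{lem:schwarz},
\[
 \|f_j\|_{\sC_1}\le\|f\|_Z\;r^{-j(1-\varepsilon/(3c))}.
\]
So over $\sC_1$ the series converges for $\|u\|\le r^{1-\delta}$. This region
lies in $Z'$ by \eqref{incl}, as $\delta\le1/3$. Hence $\theta_g$ extends to
it.

The completions of $\sN$ and of $\fV$ along $C\setminus D$ are formally
smooth affine formal $W$-schemes. The identification of their reductions
modulo $p$, made in Subsection~\ref{ss:model}, therefore lifts to an
isomorphism. This isomorphism matches the tubes of each radius at least
$|p|$. It carries $g$ to the tautological map, hence $\theta_g$ to $\theta$.
This proves the claim.

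Starting from $r=|p|$ and iterating, we see that $\theta$ extends to a
horizontal isomorphism on the open tube $\{|t|<1\}$. As $\sG$ is trivial on
the residue disc of a closed point of $C\cap V$, the connection $\sE_\fV$ is
trivial on the residue polydisc of that point. We conclude by
Lemma~\ref{lem:transfer}. \qed

\begin{remark}
One cannot replace ``ample'' by ``nef''. Take a fibre $C$ of
$C\times C'\to C'$, and pull back a non-convergent isocrystal from $C'$.
\end{remark}

\subsection{Proof of Corollary~\ref{cor:curve}}
Here $k$ is again any perfect field. By Subsection~\ref{ss:sub} and GAGA, the
isocrystals on $C$ form a full subcategory, closed under subquotients, of the
connections on $\sC_K$. So (1) follows by applying Theorem~\ref{thm:lef}
repeatedly. By (1), an isocrystal and the associated connection generate
equivalent Tannakian categories, which gives (2). In (3), the assertion on
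convergence follows from Theorem~\ref{thm:conv}, as the normal bundle of $C$
is an iterated extension of ample line bundles. The other assertions follow
from the bijection on subobjects and from full faithfulness. \qed

\section{Chern classes modulo algebraic equivalence}\label{s:chern}

In this section we prove Theorem~\ref{thm:chern}. Fix an ample line bundle
$\sO(1)$ on $X$. We use three known results.
\begin{enumerate}
\item For a lattice $E$, the crystalline Chern classes of $E_X$ vanish in
positive degrees \cite{Bha23}.
\item An irreducible isocrystal has a lattice $E$ such that $E_X$ is torsion
free and slope semistable as a module with connection
\cite[Prop.~4.1]{ES18}.
\item Torsion free sheaves with a given Hilbert polynomial and bounded
maximal slope form a bounded family \cite[Thm.~4.2]{Lan04}.
\end{enumerate}

The class of $E_X$ in $K_0(X)$ depends only on the isocrystal $\sE$
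represented by $E$. Indeed it suffices to compare lattices with
$pE\subset E'\subset E$, and then both reductions are extensions of the
sheaves given by $E/E'$ and $E'/pE$, in opposite orders. Taking saturated
sublattices, one sees that this class is additive in $\sE$. So we may assume
that $\sE$ is irreducible, say of rank $b$.

By Proposition~\ref{prop:frob}, $F^{n*}\sE$ is irreducible for all $n\ge0$.
Let $G_n$ be the value on $X$ of a lattice of $F^{n*}\sE$ as in (2). By (1)
and Riemann--Roch, $G_n$ has the Hilbert polynomial of $\sO_X^{\oplus b}$.
Choose $l\ge0$ such that $\Omega^1_X$ is a subbundle of a sum of copies of
$\sO(l)$. No proper non-zero step $G'$ of the Harder--Narasimhan filtration
of $G_n$ is horizontal. So the second fundamental form gives a non-zero map
$G'\to(G_n/G')(l)$. Hence consecutive slopes of $G_n$ differ by at most the
degree of $\sO(l)$, and the maximal slope of $G_n$ is bounded independently
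of $n$.

By (3) the $G_n$ form a bounded family. So the classes $c_i(G_n)$ take only
finitely many values modulo algebraic equivalence. On the other hand,
$F^{n*}E$ is also a lattice of $F^{n*}\sE$, whence
\[
 c_i(G_n)=c_i(F^{n*}E_X)=p^{in}\,c_i(E_X)\quad\text{in }CH^i(X).
\]
Thus $(p^{in}-p^{in'})\,c_i(E_X)$ is algebraically equivalent to zero for
some $n>n'$.

Finally, an algebraically trivial class is a sum of images of points of
Jacobians under correspondences. Over $\overline\F_p$ such points are
torsion. \qed

\end{document}
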